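\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem*{questionno}{Question}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\At}{\operatorname{At}}
\newcommand{\End}{\operatorname{End}}
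\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[The Kodaira problem over a surface]{The Kodaira problem for K\"ahler manifolds that are projective over a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study algebraic approximations of compact K\"ahler manifolds that admit a projective morphism to a K\"ahler surface. We prove that every such manifold, and every compact K\"ahler manifold bimeromorphic to one, has arbitrarily small projective deformations. There is no hypothesis on the dimension or on the fibres. In particular, the Kodaira problem has a positive answer whenever the rational quotient has dimension at most two. This extends the theorems of Schrack and Lin on uniruled threefolds to all dimensions.

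A special case is that every projectivized vector bundle over a K3 surface has an algebraic approximation. We show that this fails for a bundle of rank four over an irreducible hyperk\"ahler fourfold.
\end{abstract}

\setcounter{tocdepth}{2}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
An \emph{algebraic approximation} of a compact complex space $X$ is a proper flat family $\mathcal X\to(D,0)$ with central fibre $X$ such that $X_{t_j}$ is projective for some sequence $t_j\to0$. Kodaira \cite{Kod63} proved that every compact K\"ahler surface has one, and Buchdahl \cite{Buc06,Buc08} gave a proof that avoids the classification of surfaces. The \emph{Kodaira problem} asks which compact K\"ahler manifolds of higher dimension have an algebraic approximation. Two of the main results on it point in opposite directions.

\begin{theorem}[{Voisin \cite{Voi04}}]\label{voisin}
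In every dimension at least four there is a compact K\"ahler manifold that is not homotopy equivalent to a projective manifold.
\end{theorem}

\begin{theorem}[{Lin \cite{Lin17,Lin20}}]\label{lin}
A compact K\"ahler manifold $X$ has an algebraic approximation if $\dim X=3$, or if its algebraic dimension satisfies $a(X)\geq\dim X-1$.
\end{theorem}

Most positive results come from one of two methods.

\begin{enumerate}[(1)]
\item Green's density criterion (Lemma \ref{green}) finds projective fibres in any family over a smooth base whose Kodaira--Spencer map is large enough. It works best when the canonical class is trivial, since one can then control the obstructions; see \cite{Cao15,Gra18,BGL22}.

\smallskip
\item A fibration in tori can be reglued by translations along its fibres. This is Kodaira's method for elliptic surfaces. It was developed in higher dimension by Claudon--H\"oring--Lin \cite{CHL19} and by Lin \cite{Lin17,Lin20}.
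\end{enumerate}

Neither method applies directly to uniruled manifolds, and these include the strongest counterexamples: Voisin \cite{Voi06} constructed uniruled K\"ahler manifolds none of whose smooth bimeromorphic models can be approximated. Graf--Schwald \cite{GS20} showed that a Mori fibre space need not have an algebraic approximation when its base has one. On the positive side, Demailly--Eckl--Peternell \cite{DEP05} studied projective bundles over tori, Schrack \cite{Sch12} treated certain $\PP^1$-bundles and conic bundles over surfaces, and Lin \cite{Lin17} settled all uniruled threefolds. These results leave the following question.

\begin{questionno}
Let $X$ be a compact K\"ahler manifold with a projective morphism to a K\"ahler surface. Does $X$ have an algebraic approximation?
\end{questionno}

To our knowledge this was open for $\dim X\geq4$, even for arbitrary projective bundles over K3 surfaces. The difficulty is that $X$ may have obstructed deformations, and that a given approximation of the surface need not lift to $X$.

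\subsection{Main results}
Manifolds are connected, and a \emph{surface} is a compact complex manifold of dimension two. Our first result answers the question, and does so for every K\"ahler bimeromorphic model.

\begin{bigthm}\label{A}
Let $X$ be a compact K\"ahler manifold. Suppose that $X$ is bimeromorphic to a compact complex manifold that admits a projective morphism to a K\"ahler surface. Then $X$ has an algebraic approximation.
\end{bigthm}

We deduce it from a statement in which $X$ may be singular, reducible or non-reduced. We write $\PP(E)=\operatorname{Proj}\Sym E$.

\begin{bigthm}\label{B}
Let $S$ be a minimal K\"ahler surface, $E$ a holomorphic vector bundle on $S$, and $X\subset\PP(E)$ a closed complex subspace. Then there are a deformation $(S_t,E_t,X_t)$ of $(S,E,X)$ over a polydisc and a sequence $t_j\to0$ such that $S_{t_j}$ is projective. In particular, $E_{t_j}$ is algebraic and $X_{t_j}$ is projective.
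\end{bigthm}

The bundle $E$ is not assumed to be simple or semistable.

Recall that the \emph{rational quotient} of a compact K\"ahler manifold is the base of its maximal rationally connected fibration \cite{Cam04}. It has dimension at most two for every uniruled threefold.

\begin{bigcor}\label{Cor}
Every compact K\"ahler manifold whose rational quotient has dimension at most two has an algebraic approximation.
\end{bigcor}

By Theorem \ref{voisin}, the surface in Theorem \ref{A} cannot be replaced by a fourfold. This remains so for projective bundles over the closest analogues of K3 surfaces.

\begin{bigthm}\label{D}
There are a K3 surface $S$ and a holomorphic vector bundle $E$ of rank four on the hyperk\"ahler fourfold $S^{[2]}$ such that $\PP(E)$ has no algebraic approximation.
\end{bigthm}

We do not know whether Theorem \ref{A} holds over threefolds.

\subsection{Proof strategy for Theorems A and B}
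We do not study all deformations of $(S,E,X)$. We choose a small sheaf $\cA$ of infinitesimal automorphisms of the triple, and use only the deformations obtained by regluing with $\cA$. We need these to be unobstructed, and to move $S$ enough for Green's criterion. Both properties come from the lack of meromorphic functions on $S$.

\smallskip
\noindent(1) \emph{Algebraic dimension one.} Here $S$ is an elliptic surface over a curve. We show that the translation vector field of a general fibre lifts to $E$ and preserves $X$. We can then work with a coherent sheaf of Lie algebras on the curve, where there is no $H^2$. This lifts Kodaira's regluing from $S$ to the triple.

\smallskip
\noindent(2) \emph{Algebraic dimension zero.} Here $S$ is a K3 surface or a torus. We take $\cA$ to be generically the Atiyah algebra of a minimal meromorphic reduction of the structure group of $E$. By Serre duality, obstructions are detected by $\OO_S$-linear maps $\cA\to\OO_S$. Minimality forces each such map to define a homomorphism of Lie algebras to the Atiyah algebra of $\OO_S$, whose deformation problem is unobstructed. The same computation shows that if Green's criterion failed, a K\"ahler class would lie in $\NS(S)\otimes\R$.

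\smallskip
Reducing a structure group by means of tensors is a classical idea; compare \cite{Bog78}. So is killing obstructions by a map to an unobstructed problem; see \cite{Man04}. By a different method, based on twistor families, Verbitsky \cite{Ver08} compared coherent sheaves on general K3 surfaces and tori. The example in Theorem \ref{D} encodes the graph of an automorphism in a vector bundle. The use of such graphs is due to Voisin \cite{Voi04} and, for K3 surfaces, to Oguiso \cite{Ogu08}.

\tableofcontents

\section{Joint deformations of $(S,E,X)$}\label{prelim}

Let $S$ be a surface with a K\"ahler form $\omega$, let $E$ be a holomorphic vector bundle of rank $r$ on $S$, and let $X\subset\PP(E)$ be a closed complex subspace. Since $S$ is compact, $X$ is cut out by a coherent subsheaf
\[
\cI\subset\Sym^kE
\]
for some $k$. We fix $\cI$.

\begin{definition}
A \emph{deformation} of $(S,E,X)$ over a pointed complex space $(D,0)$ consists of a proper smooth morphism $\mathcal S\to D$, a vector bundle $\mathcal E$ on $\mathcal S$, a closed subspace $\mathcal X\subset\PP(\mathcal E)$ flat over $D$, and an identification of the central fibre with $(S,E,X)$. A \emph{formal deformation} over $\C[[t_1,\dots,t_m]]$ is a compatible system of deformations over the Artinian quotients of this ring.
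\end{definition}

\subsection{Sheaves of Lie algebras}\label{lie}
Let $\At(E)$ be the sheaf of differential operators on $E$ of order at most one with scalar symbol. It is a sheaf of Lie algebras, and there is an exact sequence
\[
0\longrightarrow\End E\longrightarrow\At(E)\stackrel{\rho}{\longrightarrow}T_S\longrightarrow0.
\]
A finite-dimensional algebraic representation $W$ of $\GL_r$ gives an associated bundle $W(E)$, on which $\At(E)$ acts. For a coherent subsheaf $\cF\subset W(E)$, put
\[
\At(E,\cF)=\{a\in\At(E): a(\cF)\subset\cF\}.
\]
This sheaf is closed under the bracket. It is coherent, because it is the kernel of the $\OO_S$-linear map $\At(E)\to\mathcal Hom(\cF,W(E)/\cF)$.

Let $\mathfrak a$ be a sheaf of complex Lie algebras on a manifold $M$. For a local Artin $\C$-algebra $R$ with maximal ideal $\mathfrak m_R$, put
\[
\Def_{\mathfrak a}(R)=H^1\bigl(M,\exp(\mathfrak a\otimes\mathfrak m_R)\bigr).
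\]
The tangent space of this functor is $H^1(M,\mathfrak a)$. A surjection $R'\to R$ whose kernel $J$ is killed by $\mathfrak m_{R'}$ gives a central extension
\[
1\longrightarrow\mathfrak a\otimes J\longrightarrow\exp(\mathfrak a\otimes\mathfrak m_{R'})\longrightarrow\exp(\mathfrak a\otimes\mathfrak m_R)\longrightarrow1.
\]
So each element of $\Def_{\mathfrak a}(R)$ has an obstruction class in $H^2(M,\mathfrak a)\otimes J$, which vanishes exactly when the element lifts to $R'$. These classes are functorial for homomorphisms of sheaves of Lie algebras. We call $\mathfrak a$ \emph{unobstructed} if they all vanish.

If $\mathfrak a\subset\At(E,\cI)$, then $\exp(\mathfrak a\otimes\mathfrak m_R)$ acts on $(\OO_S\otimes R,E\otimes R)$ and preserves $\cI\otimes R$. A cocycle therefore glues trivial local deformations into a deformation of $(S,E,X)$. For $\kappa\in H^1(S,\mathfrak a)$, the underlying first-order deformation of $S$ has class $\rho(\kappa)$.

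\subsection{From formal deformations to algebraic approximations}
We use Green's criterion in the following form.

\begin{lemma}[{\cite[Proposition 5.20]{Voi03}, \cite{Buc06}}]\label{green}
Let $\mathcal S\to(D,0)$ be a deformation of $S$ over a complex manifold, with Kodaira--Spencer map $\kappa$. Suppose that
\[
T_0D\longrightarrow H^2(S,\OO_S),\qquad v\longmapsto\kappa(v)\lrcorner[\omega],
\]
is surjective. Then $S_{t_j}$ is projective for some sequence $t_j\to0$.
\end{lemma}

\begin{proposition}\label{criterion}
Suppose that $(S,E,X)$ has a formal deformation over $\C[[t_1,\dots,t_m]]$, with Kodaira--Spencer classes $\kappa_1,\dots,\kappa_m\in H^1(S,T_S)$, such that the classes $\kappa_i\lrcorner[\omega]$ span $H^2(S,\OO_S)$. Then the conclusion of Theorem \ref{B} holds for $(S,E,X)$.
\end{proposition}

\begin{proof}
The pair $(S,E)$ has a semi-universal deformation $(\mathcal S_K,\mathcal E_K)$ over an analytic germ $K$ \cite{ST81}; see also \cite{Hua95,CS16}. Let $H$ be the germ at $[X]$ of the relative Douady space of $\PP(\mathcal E_K)\to K$ \cite{Pou69}. By the versality of $K$ and the universal property of $H$, the given formal deformation is induced by a formal map $(\C^m,0)\to H$.

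By Artin's approximation theorem \cite{Art68}, some holomorphic map $(\C^m,0)\to H$ agrees with this formal map to first order. It defines a deformation of $(S,E,X)$ over a polydisc with the same classes $\kappa_i$. Lemma \ref{green} gives projective fibres $S_{t_j}$ with $t_j\to0$. The assertions on $E_{t_j}$ and $X_{t_j}$ follow from GAGA.
\end{proof}

We also need Horikawa's costability theorem, in the following special case.

\begin{lemma}[{\cite{Hor76}}]\label{costable}
Let $\mu:M'\to M$ be a holomorphic map of compact complex manifolds with $R\mu_*\OO_{M'}=\OO_M$. Then every deformation of $M'$ over a smooth germ admits a map, over that germ and extending $\mu$, to a deformation of $M$.
\end{lemma}

Finally, we will use several times that a surface is projective as soon as it carries a line bundle of positive self-intersection \cite[Theorem IV.6.2]{BHPV04}.

\section{Theorems \ref{A}, \ref{B} and Corollary \ref{Cor}: proofs}

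If $a(S)=2$, then $S$ is projective and the trivial deformation proves Theorem \ref{B}. We treat the other two cases in turn.

\subsection{Proof of Theorem \ref{B} in algebraic dimension one}
Suppose that $a(S)=1$. The algebraic reduction is an elliptic fibration $h:S\to B$ onto a smooth compact curve \cite[Chapter VI]{BHPV04}. Write $F_b$ for the fibre over $b$. Then
\begin{equation}\label{degzero}
L\cdot F_b=0\quad\text{for every line bundle $L$ on $S$},
\end{equation}
since otherwise $(L+nF_b)^2>0$ for a suitable integer $n$. Hence every proper closed analytic subset of $S$ lies in finitely many fibres. In particular, a coherent sheaf on $S$ is locally free near $F_b$ for \emph{general} $b$, by which we mean all $b$ outside a finite set.

\setcounter{step}{0}
\begin{step}
The restriction $E|_{F_b}$ is semistable of degree zero for general $b$.
\end{step}

The degree is zero by \eqref{degzero}. Put $V=E^{\otimes2r}$, and let $\cJ$ be the image of $h^*h_*V\to V$. For general $b$, the sheaf $V/\cJ$ is locally free near $F_b$, and $h_*V$ commutes with base change at $b$. So $\cJ|_{F_b}$ is the subsheaf of $V|_{F_b}$ generated by global sections. It has degree zero, by \eqref{degzero} for $\det\cJ$. A globally generated bundle of degree zero on a curve is trivial.

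If $E|_{F_b}$ were unstable, it would have a semistable subbundle of slope at least $1/r$. The $2r$-th tensor power of this subbundle is semistable of slope at least two. On an elliptic curve such a bundle is globally generated. It would therefore lie in the trivial bundle $\cJ|_{F_b}$, which is impossible.

\begin{step}
A connection on the general fibre.
\end{step}

\begin{lemma}\label{connection}
Let $V$ be a semistable bundle of degree zero on an elliptic curve $F$. Then $V$ has a holomorphic connection that preserves every subbundle of degree zero of $\Sym^kV$.
\end{lemma}

\begin{proof}
Let $z$ be a flat coordinate on $F$. Consider the holomorphic bundles whose Dolbeault operator has the form
\begin{equation}\label{normalform}
\nabla^{0,1}+N\,d\bar z,
\end{equation}
where $\nabla$ is a flat unitary connection and $N$ is a parallel nilpotent endomorphism. On such a bundle, $\nabla^{1,0}$ is a holomorphic connection. Direct sums, tensor products, symmetric powers and exterior powers inherit the form \eqref{normalform}. Every line bundle of degree zero has this form, with $N=0$.

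Every holomorphic section $s$ of such a bundle is $\nabla$-parallel. Indeed, $\nabla_{\bar z}s=-Ns$, so $\nabla_{\bar z}^{\,n}s=0$ for large $n$. The operator $\nabla_{\bar z}$ commutes with its formal adjoint $-\nabla_z$. It follows that $\nabla_{\bar z}s=\nabla_zs=0$.

Take $\nabla$ trivial and $N$ a single Jordan block. The resulting bundle is an iterated extension of copies of $\OO_F$, and has $h^0=1$ by the last paragraph. So it is indecomposable. By Atiyah's classification \cite{Ati57}, $V$ is a direct sum of such bundles twisted by line bundles of degree zero. Hence $V$ has the form \eqref{normalform}.

Finally, a subbundle $U\subset\Sym^kV$ of rank $l$ and degree zero gives a nowhere vanishing holomorphic section of $\Lambda^l(\Sym^kV)\otimes(\det U)^{-1}$. This section is parallel, so $\nabla^{1,0}$ preserves $U$.
\end{proof}

\begin{step}
Regluing over the curve.
\end{step}

Let $\cA\subset\At(E,\cI)$ be the subsheaf of operators whose symbol is tangent to the fibres of $h$. It is closed under the bracket, and it is the kernel of the $\OO_S$-linear map
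\[
\At(E)\longrightarrow\mathcal Hom(\cI,\Sym^kE/\cI)\oplus h^*T_B.
\]
For general $b$, both $\Sym^kE/\cI$ and the cokernel of this map are locally free near $F_b$. Hence $\cA|_{F_b}$ is the sheaf of operators in $\At(E|_{F_b})$ that preserve the subbundle $\cI|_{F_b}$. This subbundle has degree zero by \eqref{degzero}. By Step 1 and Lemma \ref{connection}, $\cA|_{F_b}$ has a global section with symbol $\partial/\partial z$.

The direct image $\mathfrak a=h_*\cA$ is a coherent sheaf of Lie algebras on $B$. Its fibre at a general point $b$ is $H^0(F_b,\cA|_{F_b})$. Contracting the symbol with $[\omega]\in H^1(S,\Omega_S^1)$ defines a map
\[
\mathfrak a\longrightarrow R^1h_*\OO_S.
\]
This map is surjective at general points, because $\partial/\partial z\,\lrcorner\,[\omega|_{F_b}]\neq0$ in $H^1(F_b,\OO_{F_b})$. Its cokernel thus has finite support. As $B$ is a curve, the induced map
\begin{equation}\label{surj}
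H^1(B,\mathfrak a)\longrightarrow H^1(B,R^1h_*\OO_S)=H^2(S,\OO_S)
\end{equation}
is surjective. The Leray spectral sequence is compatible with cup products. So, up to sign, \eqref{surj} is the composite of $H^1(B,\mathfrak a)\to H^1(S,\cA)$ with $\kappa\mapsto\rho(\kappa)\lrcorner[\omega]$.

Since $H^2(B,\mathfrak a)=0$, the sheaf $\mathfrak a$ is unobstructed. A basis of $H^1(B,\mathfrak a)$ therefore extends to a formal element of $\Def_{\mathfrak a}$ over a power series ring. A cocycle for $\mathfrak a$ on a cover of $B$ is a cocycle for $\cA$ on the preimage cover of $S$. We obtain a formal deformation of $(S,E,X)$ to which Proposition \ref{criterion} applies. \qed

\subsection{Proof of Theorem \ref{B} in algebraic dimension zero}
Suppose that $a(S)=0$. Since $S$ is minimal and K\"ahler, it is a K3 surface or a torus \cite[Chapter VI]{BHPV04}. Let $\sigma$ be a nowhere vanishing holomorphic $2$-form. Every meromorphic $2$-form on $S$ is a constant multiple of $\sigma$. A \emph{Zariski open set} will mean the complement of a proper closed analytic subset of $S$.

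\setcounter{step}{0}
\begin{step}
A minimal reduction of the structure group.
\end{step}

Let $\Fr\to S$ be the frame bundle of $E$.

\begin{lemma}\label{reduction}
There are an algebraic subgroup $G\subset\GL_r$, a Zariski open set $S^\circ$ and a holomorphic principal $G$-bundle $P\subset\Fr|_{S^\circ}$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The group $G$ is the stabilizer of a subspace $W_0$ of a representation $W$ of $\GL_r$, and $P\times^GW_0$ is the restriction of a coherent subsheaf $\cF\subset W(E)$.
\item For every representation $W'$ of $\GL_r$, every coherent subsheaf of $W'(E)$ equals $P\times^GW_0'$ over some Zariski open set, for a $G$-stable subspace $W_0'\subset W'$.
\item For every algebraic character $G\to\C^*$, the associated line bundle on $S^\circ$ extends to $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any representation $W$ and any coherent subsheaf $\cF\subset W(E)$, of rank $l$. Reading the fibre of $\cF$ in a frame defines a $\GL_r$-equivariant meromorphic map
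\[
u:\Fr\dashrightarrow\operatorname{Gr}(l,W).
\]
Let $Z$ be the Zariski closure of its image. It is irreducible and $\GL_r$-stable. An invariant rational function on $Z$ pulls back to an invariant meromorphic function on $\Fr$. This descends to $S$, so it is constant. By Rosenlicht's theorem \cite{Ros63}, an irreducible variety with no non-constant invariant rational function has a dense open orbit. Let $O\subset Z$ be this orbit.

Let $S^\circ$ be the set of points over which $\cF$ is a subbundle and $u$ takes values in $O$. Its complement is given locally by polynomial equations in the $l\times l$ minors of a set of generators of $\cF$. So $S^\circ$ is a Zariski open set. For any $W_0\in O$, with stabilizer $G$, the set $P=u^{-1}(W_0)$ is a principal $G$-bundle over $S^\circ$, and (i) holds.

Algebraic subgroups of $\GL_r$ satisfy the descending chain condition. We may therefore choose $(W,\cF,W_0)$ so that $G$ is minimal for inclusion.

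To prove (ii), let $\cF'\subset W'(E)$ be coherent. Apply the construction to $\cF\oplus\cF'$. As base point in the open orbit, take the value $W_0\oplus W_0'$ at a frame of $P$ over a general point. Its stabilizer is $G\cap\operatorname{Stab}(W_0')$, which equals $G$ by minimality. Over a Zariski open set, the new principal bundle is contained in $P$ and has the same group, so it equals $P$. There we have $\cF'=P\times^GW_0'$.

To prove (iii), recall that every representation of $G$ has the form $W_1/W_2$, for $G$-stable subspaces $W_2\subset W_1$ of a representation $W'$ of $\GL_r$. Each $W_i$ defines an equivariant algebraic map from $O=\GL_r/G$ to a Grassmannian of $W'$. Its composite with $u$ is meromorphic. Hence $P\times^GW_i$ extends to a coherent subsheaf $\cF_i\subset W'(E)$. When $W_1/W_2$ is the given character, $\det\cF_1\otimes(\det\cF_2)^{-1}$ is the required extension.
\end{proof}

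With $\cF$ as in (i), define
\[
\cA=\At(E,\cF)\cap\At(E,\cI).
\]
This is a coherent sheaf of Lie algebras on all of $S$. Shrink $S^\circ$ so that (ii) holds for $\cI$ over $S^\circ$, and let $\mathfrak g$ be the Lie algebra of $G$. In a local frame given by a section of $P$, both $\cF$ and $\cI$ are constant subbundles. So in such a frame
\begin{equation}\label{local}
\cA=\{\xi+A:\ \xi\in T_S,\ A\in\mathfrak g\otimes\OO_S\}.
\end{equation}
In particular, $\rho:\cA\to T_S$ is surjective over $S^\circ$.

\begin{step}
Linear forms on $\cA$.
\end{step}

For a local $\OO_S$-linear map $\varphi:\cA\to\OO_S$, define an alternating $\OO_S$-bilinear form by
\[
d\varphi(a,b)=\rho(a)\bigl(\varphi(b)\bigr)-\rho(b)\bigl(\varphi(a)\bigr)-\varphi([a,b]).
\]
Let $\Omega^1_{\mathrm c}$ be the sheaf of closed holomorphic $1$-forms. We write $\cl:H^1(\Omega^1_{\mathrm c})\to H^2(\C)$ for the connecting map of the sequence $0\to\C\to\OO\to\Omega^1_{\mathrm c}\to0$, on $S$ or on $S^\circ$. The next lemma is the heart of the proof.

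\begin{lemma}\label{key}
Let $e=(e_{\alpha\beta})$ be a cocycle of closed holomorphic $1$-forms on an open cover $(U_\alpha)$ of $S$, such that $\cl(e)$ has type $(1,1)$. Suppose that there are $\OO_S$-linear maps $\varphi_\alpha:\cA|_{U_\alpha}\to\OO_{U_\alpha}$ with
\[
\varphi_\beta-\varphi_\alpha=e_{\alpha\beta}\circ\rho.
\]
Then $d\varphi_\alpha=0$ for all $\alpha$, and $\cl(e)\in\NS(S)\otimes\C$.
\end{lemma}

\begin{proof}
The $\varphi_\alpha$ agree on the kernel of $\rho:\cA\to T_S$, so they define a global linear form on it. The graph of this form is a coherent subsheaf of $\End E\oplus\OO_S$. By Lemma \ref{reduction}(ii), after shrinking $S^\circ$, the form is induced by a $G$-invariant element $\chi\in\mathfrak g^*$.

Refine the induced cover of $S^\circ$ so that $P$ has a section $p_\alpha$ over each member, with $p_\beta=p_\alpha g_{\alpha\beta}$. In the frame $p_\alpha$, and in the notation of \eqref{local},
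\[
\varphi_\alpha(\xi+A)=\theta_\alpha(\xi)+\chi(A)
\]
for a holomorphic $1$-form $\theta_\alpha$. Since $\chi$ is constant and kills $[\mathfrak g,\mathfrak g]$, we get $d\varphi_\alpha=\rho^*d\theta_\alpha$.

As the $e_{\alpha\beta}$ are closed, the forms $d\varphi_\alpha$ glue over all of $S$. Since $\rho$ is generically surjective, the $d\theta_\alpha$ are therefore the restrictions of a meromorphic $2$-form on $S$. Thus
\begin{equation}\label{curvature}
d\theta_\alpha=c\,\sigma\qquad\text{for a constant }c\in\C.
\end{equation}
In the frame $p_\beta$, the operator $\xi+A$ becomes $\xi+g_{\alpha\beta}^{-1}Ag_{\alpha\beta}+g_{\alpha\beta}^{-1}\xi(g_{\alpha\beta})$. Using the invariance of $\chi$, we find that on $S^\circ$
\begin{equation}\label{cocycle}
e_{\alpha\beta}=(\theta_\beta-\theta_\alpha)+\chi\bigl(g_{\alpha\beta}^{-1}dg_{\alpha\beta}\bigr).
\end{equation}

We now compute the class of each term on the right. By \eqref{curvature}, the first has class $\pm c[\sigma]$.

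For the second, note that the Lie algebra of $[G,G]$ is spanned by the elements $\operatorname{Ad}(g)x-x$. This holds also for disconnected $G$, since $[G,G^0]$ has finite index in $[G,G]$. So $\chi$ factors through the Lie algebra of $G/[G,G]$, which is the product of a diagonalizable group and a vector group. Hence
\[
\chi=\sum_la_l\,d\chi_l+d\psi
\]
for some $a_l\in\C$ and algebraic homomorphisms $\chi_l:G\to\C^*$ and $\psi:G\to(\C,+)$. The second term of \eqref{cocycle} is then
\[
\sum_la_l\,d\log\chi_l(g_{\alpha\beta})+d\bigl(\psi(g_{\alpha\beta})\bigr).
\]
The last summand comes from $H^1(S^\circ,\OO)$, so $\cl$ kills it. The other summands give multiples of Chern classes of line bundles, and these extend to $S$ by Lemma \ref{reduction}(iii).

The kernel of $H^2(S,\C)\to H^2(S^\circ,\C)$ is spanned by the classes of the curves in $S\setminus S^\circ$. Therefore
\[
\cl(e)\mp c[\sigma]\in\NS(S)\otimes\C\subset H^{1,1}(S).
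\]
Comparing Hodge types gives $c=0$, and then $\cl(e)\in\NS(S)\otimes\C$. Finally, $d\varphi_\alpha$ vanishes on a dense open set, so it vanishes.
\end{proof}

\begin{step}
The sheaf $\cA$ is unobstructed.
\end{step}

Let $o\in H^2(S,\cA)\otimes J$ be an obstruction class as in \S\ref{lie}. By Serre duality, $H^2(S,\cA)$ is dual to $\Hom(\cA,\OO_S)$. So it suffices to show that $\varphi(o)=0$ for every $\varphi\in\Hom(\cA,\OO_S)$.

Lemma \ref{key} with $e=0$ gives $d\varphi=0$. This says that
\[
(\rho,\varphi):\cA\longrightarrow T_S\oplus\OO_S=\At(\OO_S)
\]
is a homomorphism of sheaves of Lie algebras. Hence $(\rho(o),\varphi(o))$ is an obstruction class for $\Def_{\At(\OO_S)}$, the deformation functor of the pair $(S,\OO_S)$. A compact K\"ahler manifold with trivial canonical bundle, together with any line bundle, has unobstructed joint deformations \cite[Theorem A]{Zha26}. (For the trivial bundle on a K3 surface or a torus, which is all we use, this is classical.) Thus $\varphi(o)=0$.

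\begin{step}
Verification of Green's criterion.
\end{step}

Write $\omega=i\partial\bar\partial f_\alpha$ locally, and put $e_{\alpha\beta}=\partial(f_\beta-f_\alpha)$. These are closed holomorphic $1$-forms. Both $\cl(e)$ and the class of $e$ in $H^1(S,\Omega^1_S)$ are non-zero multiples of $[\omega]$.

We have $[\omega]\notin\NS(S)\otimes\C$. Otherwise $[\omega]$ would lie in $\NS(S)\otimes\R$, a nearby rational class would have positive square, and $S$ would be projective. By Lemma \ref{key}, the cocycle $(e_{\alpha\beta}\circ\rho)$ is therefore not a coboundary on any refinement of the cover. In other words,
\[
\rho^*[\omega]\neq0\quad\text{in}\quad H^1\bigl(S,\mathcal Hom(\cA,\OO_S)\bigr)\subset\Ext^1(\cA,\OO_S).
\]
By Serre duality, there is $\kappa\in H^1(S,\cA)$ such that $\rho(\kappa)\lrcorner[\omega]\neq0$ in the one-dimensional space $H^2(S,\OO_S)$. By Step 3, $\kappa$ extends to a formal deformation of $(S,E,X)$ over $\C[[t]]$. Proposition \ref{criterion} now completes the proof of Theorem \ref{B}. \qed

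\subsection{Proof of Theorem \ref{A}}
Let $Y$ be a compact complex manifold bimeromorphic to $X$, with a projective morphism $Y\to S$ to a K\"ahler surface. A composite of projective morphisms of compact complex spaces is projective, so we may assume that $S$ is minimal. By Hironaka's resolution of indeterminacies, there is a projective modification $X'\to Y$, with $X'$ smooth, such that the induced map $\mu:X'\to X$ is holomorphic.

The morphism $X'\to S$ is projective, so $X'$ embeds in $\PP(\mathcal G)$ for a coherent sheaf $\mathcal G$ on $S$. By Schuster's theorem \cite{Sch82}, every coherent sheaf on a surface is a quotient of a vector bundle. Hence $X'\subset\PP(E)$ for a vector bundle $E$. Theorem \ref{B} gives a deformation of $X'$ over a polydisc with projective fibres $X'_{t_j}$, where $t_j\to0$. After shrinking the polydisc, this family is smooth.

Since $R\mu_*\OO_{X'}=\OO_X$, Lemma \ref{costable} gives a deformation $(X_t)$ of $X$ and maps $\mu_t:X'_t\to X_t$. These maps have degree one, so $X_{t_j}$ is Moishezon. For large $j$ it is also K\"ahler, being a small deformation of $X$. By Moishezon's theorem it is projective. \qed

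\subsection{Proof of Corollary \ref{Cor}}
We check by a standard argument that Theorem \ref{A} applies. Blowing up $X$, we obtain a compact K\"ahler manifold $X'$ and a surjective holomorphic map $f:X'\to S$ onto a compact K\"ahler manifold of dimension at most two, whose general fibre $F$ is rationally connected. Put $d=\dim F$, and let $\omega'$ be a K\"ahler form on $X'$ with $\int_F\omega'^{\,d}=1$.

The fibre $F$ has no non-zero holomorphic forms of positive degree. So a holomorphic $2$-form $\alpha$ on $X'$ is a pull-back over a dense open subset of $S$. It is then the pull-back of the holomorphic $2$-form $f_*(\alpha\wedge\omega'^{\,d})$. Thus
\begin{equation}\label{twoforms}
H^{2,0}(X')=f^*H^{2,0}(S).
\end{equation}
If $\dim S\leq1$, this gives $H^{2,0}(X)=0$, and $X$ is projective.

Suppose that $\dim S=2$. Consider the morphism of Hodge structures
\[
s:H^2(X',\Q)\longrightarrow H^2(S,\Q),\qquad s(\alpha)=f_*\bigl(\alpha\cup\operatorname{td}_d(X')\bigr).
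\]
We have $s\circ f^*=\chi(\OO_F)\cdot\mathrm{id}=\mathrm{id}$. By \eqref{twoforms}, the kernel of $s$ is of type $(1,1)$. Write $[\omega']=f^*s[\omega']+\beta$ with $\beta\in(\ker s)\otimes\R$. For a rational class $\beta'\in\ker s$ close to $\beta$, the class $f^*s[\omega']+\beta'$ is still K\"ahler. A multiple of $\beta'$ is then the first Chern class of an $f$-ample line bundle. So $f$ is projective, and Theorem \ref{A} applies. \qed

\section{A projective bundle with no algebraic approximation}

\begin{proof}[Proof of Theorem \ref{D}]
We construct a bundle whose second Chern class determines the period of the base.

\setcounter{step}{0}
\begin{step}
A Kummer surface with an automorphism.
\end{step}

The polynomial $x^4+x+1$ has no real root. Let $\lambda_1,\bar\lambda_1,\lambda_2,\bar\lambda_2$ be its roots. Its companion matrix $\phi\in\mathrm{SL}_4(\Z)$ acts holomorphically on a complex torus $A=\R^4/\Z^4$, with eigenvalues $\lambda_1,\lambda_2$ on $H^{1,0}(A)$. Let $S$ be the Kummer surface of $A$, with exceptional curves $C_1,\dots,C_{16}$. Then
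\[
H^2(S,\Q)=V\oplus\langle C_1,\dots,C_{16}\rangle,\qquad V=H^2(A,\Q).
\]
Let $n>0$ be a multiple of the order of $\phi$ modulo $2$, to be chosen large. The automorphism $\gamma$ of $S$ induced by $\phi^n$ preserves each $C_i$.

The operator $\tau=\gamma^*+(\gamma^*)^{-1}$ on $V$ has the eigenvalues
\[
y_1=|\lambda_1|^{2n}+|\lambda_2|^{2n},\qquad y_2=2\operatorname{Re}\bigl((\lambda_1\lambda_2)^n\bigr),\qquad y_3=2\operatorname{Re}\bigl((\lambda_1\bar\lambda_2)^n\bigr),
\]
each occurring twice. For $n=1$ these formulas give the roots of the resolvent cubic $y^3-4y-1$, which is irreducible and has a root larger than $2$. For any $n$ they are the values of one integer polynomial at those roots, so they are Galois conjugate. Since $|\lambda_1\lambda_2|=1$, we have $|y_2|,|y_3|\leq2$, while $y_1>2$ and $y_1\to\infty$ as $n\to\infty$. Hence the $y_i$ are three distinct conjugate cubic numbers.

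The $y_2$-eigenspace of $\tau$ is $H^{2,0}(S)\oplus H^{0,2}(S)$. The complexification of any non-zero $\tau$-stable subspace of $V$ meets it non-trivially. So $V$ contains no non-zero class of type $(1,1)$.

\begin{step}
The bundle on $S^{[2]}$.
\end{step}

Put $L=\OO_S(C_1-C_2)$. Then $\chi(L)=0$ and $h^0(L)=h^0(L^{-1})=0$, so $L$ has no cohomology. Neither does $M=L\boxtimes L^{-1}$ on $S\times S$. Let $\Gamma\subset S\times S$ be the graph of $\gamma$. Both $M|_\Gamma$ and the determinant of the normal bundle of $\Gamma$ are trivial. Since $H^2(S\times S,M)=0$, the Serre construction gives a vector bundle $F$ of rank two with
\[
0\longrightarrow M\longrightarrow F\longrightarrow\cI_\Gamma\longrightarrow0.
\]

Let $b:Z\to S\times S$ be the blow-up of the diagonal $\Delta$, with exceptional divisor $R$. Let $\nu:Z\to Y=S^{[2]}$ be the double cover, with involution $\iota$. Then
\[
E=\nu_*b^*F
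\]
is a vector bundle of rank four on $Y$, and $\nu^*E$ is an extension of $b^*F$ by $\iota^*b^*F\otimes\OO_Z(-R)$. Put
\[
w=\tfrac18c_1(E)^2-\ch_2(E)=\tfrac18c_2(\End E).
\]
Since $\ch_2(F)=\frac12c_1(M)^2-[\Gamma]$, we get
\begin{equation}\label{w}
\nu^*w=b^*[\Gamma]+\iota^*b^*[\Gamma]+w_0,
\end{equation}
where $w_0$ is a rational quadratic expression in $R$ and the pull-backs of $c_1(L)$. In particular, $w_0$ does not depend on $n$.

\begin{step}
The class $w$ determines the period.
\end{step}

Let $(\ ,\ )$ be the Beauville--Bogomolov form of $Y$. We have an orthogonal decomposition $H^2(Y,\Q)=H^2(S,\Q)\oplus\Q\delta$, where $(\delta,\delta)=-2$ and $\nu^*\delta=R$. For $\alpha\in H^2(S,\Q)$ we have $\nu^*\alpha=b^*(\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha)$ \cite{Bea83}. By Step 1,
\[
H^2(Y,\Q)=V\oplus N,\qquad N=\NS(Y)\otimes\Q=\langle C_1,\dots,C_{16},\delta\rangle,
\]
and $N$ is negative definite.

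Define a self-adjoint endomorphism $\Phi$ of $H^2(Y,\Q)$ by $(\Phi\alpha,\beta)=\int_Yw\,\alpha\,\beta$. It is a morphism of Hodge structures, so it preserves $N$ and $V=N^\perp$. The first two terms of \eqref{w} contribute the form $\int_Zb^*[\Gamma]\,\nu^*\alpha\,\nu^*\beta$. Its values are
\[
\begin{cases}
(\alpha+\gamma^*\alpha,\ \beta+\gamma^*\beta)&\text{if }\alpha,\beta\in H^2(S,\Q),\\
0&\text{if }\alpha\in H^2(S,\Q),\ \beta=\delta,\\
-\Gamma\cdot\Delta=-(18+y_1+y_2+y_3)&\text{if }\alpha=\beta=\delta.
\end{cases}
\]
On $V$, the term $w_0$ contributes a rational multiple of $(\alpha,\beta)$. This follows from $V\perp c_1(L)$, $b_*R=0$ and $b_*R^2=-[\Delta]$. Consequently
\[
\Phi|_V=c+\tau,\qquad \Phi|_N=\Phi_0+\tfrac12(y_1+y_2+y_3)\,\pi_\delta,
\]
where $c\in\Q$ and $\Phi_0$ do not depend on $n$, and $\pi_\delta$ is the orthogonal projection onto $\Q\delta$.

The operator norm of $\Phi|_N$ is at most $\frac12y_1+O(1)$. Fix $n$ so large that $c+y_1$ is not an eigenvalue of $\Phi|_N$. Then neither is its conjugate $c+y_2$. Hence
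\begin{equation}\label{eigen}
\ker(\Phi-c-y_2)=H^{2,0}(Y)\oplus H^{0,2}(Y)\quad\text{in }H^2(Y,\C).
\end{equation}

\begin{step}
Small deformations of $\PP(E)$ are not projective.
\end{step}

Suppose that $\PP(E)$ has an algebraic approximation $(P_t)$. After resolving the singularities of the base and passing to a subsequence of the $t_j$, we may assume that the base is smooth. By Lemma \ref{costable}, for small $t$ there are a deformation $Y_t$ of $Y$ and a map $p_t:P_t\to Y_t$ deforming the projection. The manifold $Y_t$ is hyperk\"ahler, and $p_t$ is smooth with fibres $\PP^3$.

The bundles $p_{t*}T_{P_t/Y_t}$ form a deformation of the trace-free part of $\End E$. So $w$ remains a Hodge class on $Y_t$, and $\Phi$ is an endomorphism of the Hodge structure $H^2(Y_t,\Q)$. The line $H^{2,0}(Y_t)$ is therefore an eigenline of $\Phi$. By continuity it lies in the plane \eqref{eigen}. It is also isotropic, and this plane has only two isotropic lines. Hence $H^{2,0}(Y_t)=H^{2,0}(Y)$.

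It follows that $\NS(Y_t)\otimes\Q=N$ is negative definite, so $Y_t$ is not projective. But a K\"ahler manifold dominated by a projective manifold is projective. Thus $P_t$ is not projective for any small $t$, a contradiction.
\end{proof}

\end{document}
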